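# Path decompositions of polynomially dense regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is a constant $c>0$ such that, for every large odd $d$, every $d$-regular graph with at most $d^{1+c}$ vertices can be decomposed into paths of length exactly $d$. In this range, this solves a problem of Kotzig from 1957 and proves a conjecture of Favaron, Genest and Kouider without its perfect matching hypothesis. In particular, it answers a question of Montgomery, Müyesser, Pokrovskiy and Sudakov on dense regular graphs.

## 1 Introduction

One of the oldest results on graph decompositions is Walecki's theorem that, for odd $d$, the complete graph $K_{d+1}$ decomposes into paths of length $d$. Part of this survives in any $d$-regular graph of odd degree. By a theorem of Lovász [16], such a graph on $n$ vertices decomposes into $n/2$ paths, and their average length is then $d$. It is much harder to make the lengths equal. In 1957, Kotzig [11] showed that this is possible in a cubic graph exactly when the graph has a perfect matching, and asked the following.

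**Problem 1.1.** For odd $d$, which $d$-regular graphs decompose into paths of length $d$?

Favaron, Genest and Kouider [7] proposed that Kotzig's condition is always sufficient.

**Conjecture 1.2.** For odd $d$, every $d$-regular graph with a perfect matching decomposes into paths of length $d$.

The conjecture has been verified for $5$-regular graphs without $4$-cycles [7] or without triangles [6], for graphs of girth at least $d-1$ [5], and for graphs containing the $((d-1)/2)$th power of a Hamilton cycle [4]. The closest general result is due to Montgomery, Müyesser, Pokrovskiy and Sudakov [17]. They showed that, for large $d$, all but $\varepsilon nd$ edges of any $d$-regular graph can be decomposed into paths of length $\lceil(1-\varepsilon)d\rceil$. They pointed out that the exact problem is open even when $d=\Omega(n)$, and asked for a proof that every such graph has the decomposition.

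Related problems with no constraint on the lengths are better understood. See [8] for path decompositions of dense graphs, and the recent preprints [18, 19] on the linear arboricity and Magnant–Martin conjectures. In Problem 1.1, however, every path has a prescribed length and every vertex must be an end of exactly one path.

We answer the question from [17], and do so for graphs of polynomially small density.

**Theorem 1.3.** *There are $c>0$ and $d_0$ such that the following holds for every odd $d\ge d_0$. Every $d$-regular graph with at most $d^{1+c}$ vertices can be decomposed into paths of length $d$.*

The theorem assumes neither a perfect matching nor any connectivity or expansion. Some bound on the number of vertices is therefore needed, and Section 6 gives a counterexample with $(d+1)^2$ vertices. We do not prove Conjecture 1.2 for sparser graphs.

Following [17], we locate the dense spots of the graph, route paths into them, and finish inside each spot. The main new tool is an absorber in which many paths repeatedly meet at a common vertex and are reassigned there by Hall's theorem. We also need an exact treatment of the divisibility constraints between spots, and of spots so small that the paths are almost spanning.

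## 2 Preliminaries

### 2.1 Notation

The length of a path is its number of edges. We write $d_H(v,U)$ for the number of neighbours of $v$ in $U$. A graph is *even* if all its degrees are even, and a *linear forest* is a vertex-disjoint union of paths. Implicit constants are absolute, and we omit rounding when it does not affect an exact count.

Our hierarchies are polynomial: $x\ll y$ means that $x\le y^A$ for a sufficiently large absolute constant $A$, with these constants chosen from right to left. Thus a hierarchy $1/d\ll\dots\ll1/K$ of bounded length can be satisfied by powers of $K=d^c$, if $c$ is small enough.

Each graph we decompose is declared to be either *bipartite*, with given sides, or *non-bipartite*. In the first case, an integer is *admissible* for $x,y$ if it is even and $x,y$ are on the same side, or odd and they are on opposite sides. In the second case, every integer is admissible.

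### 2.2 Proof sketch

We first partition the graph into well-connected spots with few edges between them. We then build the small portions of the $n/2$ paths that cover all the exceptional edges. What remains in each spot is a list of tasks, each asking for a path with given ends, given length and some forbidden vertices. A $((d+1)/2)$-factor tells us which parities to use, and a flow between the spots makes the lengths in each spot add up correctly.

Suppose the requested paths are noticeably shorter than the order of their spot. We can then solve the tasks while leaving a sparse even graph uncovered. To absorb this graph, let $X$ be a set of $\mu$ vertices, each joined by short paths to two hubs $h$ and $h'$. Any collection of disjoint cycles on $X$, together with these short paths, decomposes into $\mu$ paths from $h$ to $h'$. Chaining such structures absorbs many collections of cycles. At each hub, any arriving path may continue along any departing path, so Hall's theorem lets us avoid repeated vertices. Small switchers then correct the lengths.

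There remain spots that are almost cliques on about $d$ vertices. If many edges leave such a spot, then many paths spend only about half their length in it. We pack the almost spanning paths first and use the absorber for the others. If few edges leave, we finish instead with the Hamilton decomposition theorem of Kühn and Osthus [14].

### 2.3 Proof of Theorem 1.3 subject to four key lemmas

We use the following notion of connectivity.

**Definition 2.1.** An $N$-vertex graph $H$ is *$\nu$-linked through* $U\subseteq V(H)$ if, for every vertex $y$, there are sets $B_1(y)\subseteq N_H(y)$, $B_2(y),B_3(y),\dots$ with the following properties. Every vertex of $B_{j+1}(y)$ has at least $\nu N$ neighbours in $B_j(y)\cap U$. For $j\ge1/\nu$, the set $B_j(y)$ consists of all $x$ for which $j$ is admissible for $x,y$. We omit "through $U$" when $U=V(H)$.

Restricting $B_1(y)$ to the surviving neighbours of $y$, and using Chernoff's bound for the second statement, gives two facts.

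- **L1** After deleting a subgraph of maximum degree at most $\nu N/4$, the graph is $(\nu/2)$-linked through $U$.
- **L2** Let $1/N\ll p,\nu$. Keep each edge, and each vertex of $U$, independently with probability at least $p$. With high probability, the resulting graph is $(p^3\nu/2)$-linked through the resulting subset of $U$.

**Definition 2.2.** A *task* $(a,b,\ell,F)$ in $H$ asks for a path of length $\ell$ between distinct vertices $a,b$ which avoids $F\subseteq V(H)\setminus\{a,b\}$. A family of tasks is *balanced* if all its lengths are admissible, they sum to $e(H)$, and the number of tasks ending at each vertex $v$ is congruent to $d_H(v)$ modulo $2$. It is *solvable* if $H$ decomposes into paths, one for each task.

**Definition 2.3.** A family of tasks $(a_i,b_i,\ell_i,F_i)$ in an $N$-vertex graph $H$ is *$(\gamma,\nu)$-roomy* if the following hold for some $D$, some $\sigma\le1/2$, some odd $s$ with $1000/\sigma\le s\le1/\nu$, and some partition of $V(H)$ into *classes* $Y_a$, $a\in\mathbb Z_s$.

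- **A1** For each $a$, we have $|Y_a|\le2N/s$, the graph $H$ is $\nu$-linked through $Y_a$, and $d_H(v,Y_a)=(1\pm\sigma/100)D/s$ for every $v$.
- **A2** There are at most $2N$ tasks, all with $\nu N\le\ell_i\le(1-\sigma)N$. At least $\nu N$ of them have $F_i=\emptyset$.
- **A3** Each $F_i$ lies in the union of a set $F_i'$ of size at most $\gamma N$ and a collection $J_i$ of at most five classes. Each vertex lies in at most $\gamma N$ of the sets $F_i'\cup\{a_i,b_i\}$.
- **A4** For each class, the tasks for which it belongs to $J_i$ have total length at most $\sigma e(H)/20$.

Our first key lemma is the absorption result.

**Lemma 2.4.** *Let $1/N\ll\gamma\ll\nu\le1/\log N$. Every balanced $(\gamma,\nu)$-roomy family of tasks in an $N$-vertex graph is solvable.*

The next two lemmas deal with almost spanning paths.

**Lemma 2.5.** *Let $1/N\ll\varepsilon\ll\eta\le1/2$, and let $H,R$ be edge-disjoint graphs on the same $N$ vertices. Suppose that all degrees in $H$ are $D\pm\varepsilon N$, where $D\ge N/2$, and that $\delta(H)\ge2m$. Suppose that $\delta(R)\ge\eta N$ and that any two disjoint sets of size $\eta N/10$ have at least $\eta^4N^2$ edges of $R$ between them.*

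*For $i\in[m]$, let $S_i$ be a set of at least $(1-\varepsilon)N$ vertices, containing distinct $a_i,b_i$. Then $H\cup R$ has edge-disjoint $a_i,b_i$-paths with vertex sets $S_i$, which together use at most $12\varepsilon N^2$ edges of $R$.*

**Lemma 2.6.** *There is $\varepsilon_0>0$ such that the following holds for large odd $d$. Let $H$ have $N\le(1+\varepsilon_0)d$ vertices. Let $u_1,\dots,u_b$, with $b\le\varepsilon_0d$, be a list in which each vertex $v$ occurs $d-d_H(v)$ times. Let $p_1,\dots,p_b\in[0.4d,0.6d]$ be integers with*
$$\sum_jp_j+d(N-b)/2=e(H).$$
*Then $H$ decomposes into $(N-b)/2$ paths of length $d$ and, for each $j\in[b]$, a path of length $p_j$ starting at $u_j$.*

The last lemma reduces the theorem to problems inside the spots.

**Lemma 2.7.** *Let $1/d\ll\gamma_0\ll\nu\ll\theta\ll\rho\ll\beta\ll1/K$, with $d$ odd and $K\ge\log d$. Let $G$ be $d$-regular with at most $Kd$ vertices. Then $G$ has vertex-disjoint subgraphs, each with more than $d/2$ vertices and each carrying a problem of one of the kinds below, such that $G$ decomposes into paths of length $d$ if all these problems have solutions. Here $H$ is the subgraph and $N=|V(H)|$.*

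- **B1** *The problem is an instance of Lemma 2.6.*
- **B2** *The problem is a balanced $(\gamma_0,\nu)$-roomy family of tasks.*
- **B3** *$H$ is non-bipartite, $N\le1.1d$ and $\delta(H)\ge(1-\theta)d$. The problem is a balanced family of at most $2N$ tasks, with lengths in $[0.4d,d]$ and $|F_i|\le\theta d$. Each vertex lies in at most $\theta d$ of the sets $F_i\cup\{a_i,b_i\}$. Moreover, one of the following holds.*
  - **(a)** *$N\ge(1+\rho/2)d$, and at least $\rho^2d$ tasks have $F_i=\emptyset$.*
  - **(b)** *$N\le(1+\rho)d$. At least $\beta d$ tasks have length at most $0.6d$, and at least $\rho^2d$ of these have $F_i=\emptyset$. All other tasks satisfy $(1-\theta)d\le\ell_i\le N-1-|F_i|$.*

*Proof of Theorem 1.3.* Apply Lemma 2.7 with $K=d^c$. Problems of kinds **B1** and **B2** are solved by Lemmas 2.6 and 2.4.

In case **B3**(a), $H$ is $(1/10)$-linked, as we may take $B_1(y)=N_H(y)$ and $B_j(y)=V(H)$ for $j\ge2$. By **L2** and Chernoff's bound, a random partition into about $4000/\rho$ classes shows that the family is $(2\theta,\rho^4)$-roomy, with $\sigma=\rho/4$ and every $J_i$ empty. Thus Lemma 2.4 applies.

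In case **B3**(b), let $m$ be the number of tasks longer than $0.6d$, and put $D=d-2m$. As the lengths sum to $e(H)\le(1+\rho)d^2/2$, we have $D\ge\beta d/2$. For each of these $m$ tasks, choose a set $S_i\subseteq V(H)\setminus F_i$ of size $\ell_i+1$ containing $a_i,b_i$. Always omit the vertices omitted least often so far, so that each vertex lies outside only $O(\rho d)$ of the sets $S_i$.

Let $R\subseteq H$ contain each edge with probability $\beta/10$. Lemma 2.5, applied to $H-R$ and $R$ with $\eta=\beta/20$ and $\varepsilon=O(\rho)$, solves these $m$ tasks. In the remaining graph $H'$, all degrees are $D\pm O(\rho d)$, and any two disjoint sets of size $\eta N/10$ have at least $\eta^4N^2/2$ edges between them.

Hence, for each $y$, all but at most $\eta N/10$ vertices have at least $\eta^4N$ neighbours in $N_{H'}(y)$. Taking these vertices as $B_2(y)$, and $B_j(y)=V(H)$ for $j\ge3$, shows that $H'$ is $\eta^4$-linked. A random partition shows that the remaining tasks are $(2\theta,\rho^4)$-roomy with $\sigma=1/4$. They are balanced in $H'$, so Lemma 2.4 solves them. ∎

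### 2.4 Tools

We use without comment the inequalities of Chernoff, Hoeffding and Cheeger, König's edge-colouring theorem, the max-flow min-cut theorem, the integrality of flows, and the following standard facts.

- A bipartite graph with two parts of size $m$ and minimum degree at least $m/2$ has a perfect matching.
- An even graph with maximum degree at most $2k$ decomposes into $k$ vertex-disjoint unions of cycles.
- In a connected graph, any set of vertices of even size is the set of odd-degree vertices of some subgraph.
- In an $m$-vertex graph with minimum degree greater than $m/2$, any two vertices are joined by a Hamilton path.

We also need four deeper results.

**Theorem 2.8** (Hajnal and Szemerédi [9]). *A graph with maximum degree less than $k$ has a proper $k$-colouring whose colour classes differ in size by at most one.*

**Theorem 2.9** (Kostochka, Raspaud, Toft, West and Zirlin [10]). *If $k\le(2r+1)/3$, then every $(2r+1)$-regular graph with at most $2r-3(k-1)$ bridges has a $2k$-regular spanning subgraph.*

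**Theorem 2.10** (Lang and Postle [15]). *For large $\Delta$, every graph with maximum degree $\Delta$ decomposes into at most $\Delta/2+3\sqrt\Delta\log^4\Delta$ linear forests.*

An $n$-vertex digraph is a *robust $(\nu,\tau)$-outexpander* if, for every $S$ with $\tau n\le|S|\le(1-\tau)n$, at least $|S|+\nu n$ vertices have at least $\nu n$ in-neighbours in $S$.

**Theorem 2.11** (Kühn and Osthus [14]). *For every $\alpha>0$ there is $\tau>0$ such that, for all $\nu>0$ and sufficiently large $n$, every $r$-regular robust $(\nu,\tau)$-outexpander with $n$ vertices and $r\ge\alpha n$ decomposes into Hamilton cycles.*

Finally, linked graphs contain many connecting paths of prescribed lengths.

**Lemma 2.12.** *Let $1/N\ll\nu$ and let $H$ have $N$ vertices. Consider a sequence of requests, each consisting of distinct vertices $x,y$, an admissible length in $[1/\nu,\nu N/10]$, and a set $U$ through which $H$ is $\nu$-linked. Suppose that the total length is $\Lambda\le\nu^2N^2/1000$ and that each vertex is an end of at most $\nu N/20$ requests.*

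*Then there are edge-disjoint paths with the requested ends and lengths, and with interiors in the sets $U$, such that each vertex is interior to at most $1+10\Lambda/(\nu N)$ of them. Each interior can also be made to avoid a set of at most $\nu N/10$ vertices, which may depend on the earlier paths.*

*Proof.* Build the paths in turn. For length $\ell$, start at $x\in B_\ell(y)$, step into $B_{\ell-1}(y)\cap U,\dots,B_1(y)\cap U$, and then step to $y$.

Never use a vertex that is already interior to more than $10\Lambda/(\nu N)$ paths. There are at most $\nu N/10$ of these, and the used edges always form a graph of maximum degree at most $\nu N/10$. We also avoid the given set, the current path, $y$, and vertices joined by a used edge to the current vertex or to $y$. This excludes fewer than $\nu N$ choices at each step. ∎

## 3 Covering the edges outside the dense spots

In this section we prove Lemma 2.7.

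### 3.1 Finding the spots

The following is a simple polynomial analogue of the decomposition into robust components of Kühn, Lo, Osthus and Staden [13].

**Lemma 3.1.** *Let $1/d\ll\nu\ll\gamma\ll1/K$ with $K\ge\log d$. Every $d$-regular graph $G$ with at most $Kd$ vertices has vertex-disjoint $\nu$-linked subgraphs $G_1,\dots,G_q$, each with minimum degree at least $(1-\gamma)d$, which together miss at most $\gamma d$ vertices and $\gamma d^2$ edges. Each $G_i$ is either non-bipartite and induced, or bipartite and of the form $G[A,B]$.*

*Proof.* Take $\nu\ll\phi\ll\gamma$. Start with $G$ as a single non-bipartite part, and perform the following operations while possible.

- If a part splits into two sets of size at least $d/2$ with at most $\phi d^2$ edges between them, delete these edges and split the part.
- If a non-bipartite part has a bipartition with at most $\phi d^2$ edges inside the two sides, delete these edges and declare it bipartite.

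After each operation, remove every vertex that has lost at least $\gamma d/2$ edges in these operations. In the first $5K$ operations, at most $20K\phi d/\gamma\le\gamma^2d$ vertices are removed. So all parts remain non-empty, with minimum degree at least $(1-\gamma)d$. There are therefore at most $2K$ parts and at most $2K$ operations of each kind, and the bounds on missed vertices and edges follow.

Let $H$ be a final part, with $N$ vertices. Every set $S$ of at most $N/2$ vertices sends out at least $(\phi/K)d|S|$ edges. For $|S|<d/2$ this follows from the minimum degree, and otherwise from the termination of the process.

If $H$ is non-bipartite, consider a set $S$ of at most $N$ vertices in its bipartite double cover. Partition $V(H)$ into $I,O,A,B$, according to whether both, neither, only the first, or only the second copy of a vertex lies in $S$. Then $|I|\le|O|$, and at least $e(O,V(H)\setminus O)+e(A)+e(B)$ edges leave $S$. If $|O|\ge\phi d/4$, the first term is at least $\phi^3d|S|$. Otherwise at most $\phi d^2/2$ edges meet $I\cup O$, so $e(A)+e(B)\ge\phi d^2/2$.

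Thus, in either case, $H$ or its double cover is a bipartite graph of conductance at least $\phi^3$. Let $M$ be the transition matrix of the simple random walk on $H$, and let $r=\lceil\phi^{-7}\rceil$. By Cheeger's inequality, $M^r(x,y)\ge1/(4N)$ whenever $r$ is admissible for $x,y$.

For $j<r$, put $B_j(y)=\{x:M^j(x,y)\ge j/(4rN)\}$. For $j\ge r$, let $B_j(y)$ contain all $x$ for which $j$ is admissible. Now $M^{j+1}(x,y)$ is the average of $M^j(x',y)$ over the neighbours $x'$ of $x$, and each term is at most $2/d$. So each vertex of $B_{j+1}(y)$ has at least $d^2/(16rN)\ge\nu N$ neighbours in $B_j(y)$. ∎

Now take the parameters and graph of Lemma 2.7. Put $\gamma=\theta^4$ and apply Lemma 3.1 with $\sqrt\nu$ in place of $\nu$. Call the sets $V(G_i)$ *cores*, and all other vertices *exceptional*.

The non-bipartite cores and the sides of the bipartite cores form at most $2K$ sets. Each exceptional vertex has at least $d/(3K)$ neighbours in one of them. Attach it to that core, placing it on the opposite side if the core is bipartite. A *spot* is a core together with its attached vertices. The *cells* are the non-bipartite spots and the sides of the bipartite spots.

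A spot is *large* if it has more than $1.1d$ vertices, and *small* otherwise. Small spots are non-bipartite. A spot is *tight* if it has at most $(1+\rho)d$ vertices, and *isolated* if it is tight and at most $\beta d$ edges leave it.

In an isolated spot, move every exceptional vertex into the core. In any other tight spot, move into the core each exceptional vertex with no edge leaving the spot. Update the induced graphs $G_i$ accordingly. Outside the isolated spots, each core vertex is still incident with at most $\gamma d$ edges not in its graph $G_i$.

### 3.2 Choosing parities

A *link* is the set of all edges between two given cells, or inside one cell. A link, and each of its edges, is *proper* if it lies inside a non-bipartite spot or joins the two sides of a bipartite spot. There are at most $3K^2$ links and at most $\gamma d^2$ improper edges. Let $m(X,L)\in\{0,1,2\}$ be the number of ends that an edge of the link $L$ has in the cell $X$.

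**Claim 3.2.** *There are integers $g_L\equiv|L|\pmod 2$ with $|g_L|\le\min\{|L|,\ |L|/d+24K^2\}$ such that, for every cell $X$,*
$$\sum_Lm(X,L)g_L=|X|.\tag{1}$$

*Proof.* A non-empty vertex set with at most two edges leaving it has more than $d$ vertices. The forest formed by the bridges and the $2$-edge-connected components therefore has at most $K$ nodes of degree at most two. So $G$ has at most $2K$ bridges.

One of $(d\pm1)/2$ is even, so Theorem 2.9 gives a $((d+1)/2)$-regular spanning subgraph, after taking the complement in $G$ if necessary. Give its edges weight $1$ and all other edges weight $-1$. Summing over each link gives a solution to (1) with $g_L\equiv|L|\pmod2$ and $|g_L|\le|L|$.

Among all such solutions, minimise $\sum_L|y_L|$, where $y_L=g_L-|L|/d$. Note that $\sum_Lm(X,L)y_L=0$ for each $X$. Take two nodes $X^+,X^-$ for each cell. For each link $L$ between $X$ and $Y$, send flow $y_L$ along both $X^-Y^+$ and $Y^-X^+$, reversing the arcs if $y_L<0$. This is a circulation, so it is a sum of at most $6K^2$ weighted directed cycles.

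For one of these cycles, let $z_L$ be the number of its arcs coming from $L$, with the sign of $y_L$. Then $\sum_Lm(X,L)z_L=0$ for each $X$. If the cycle had weight at least $4$, then $g-2z$ would be a better solution. All weights are therefore below $4$, which gives $|y_L|\le24K^2$. ∎

### 3.3 Strands, bundles and routes

In each improper link $L$, *mark* $\min\{|L|,\lceil\beta d\rceil\}$ edges. For each exceptional vertex in a tight spot, also mark one edge from it that leaves the spot. Every edge leaving an isolated spot is marked.

We partition the edges outside $\bigcup_iG_i$ into short paths in three steps.

1. At each exceptional vertex $h$, pair up unmarked improper edges leading to core vertices in the same cell, leaving at most one for each cell. A path formed by two edges from $h$ to the same cell is a *cherry* with *centre* $h$.
2. Take each remaining improper edge, and each proper edge between exceptional vertices. At each of its exceptional ends, extend it by an unused proper edge to the core, so as to form a path. These paths are *strands*. This is possible because each exceptional vertex needs only $O(K\beta d)$ extensions.
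3. Each exceptional vertex now has an odd number of unused edges, all proper and leading to its core. Call one of them its *stub*, and pair the others into cherries.

A strand is marked, proper or improper according to the edge from which it was formed. Each vertex lies on at most $3\gamma d$ unmarked strands.

Call two vertices of $G_i$ *close* if they have at least $d/(8K)$ common neighbours in $G_i$. By inclusion–exclusion, any $4K$ vertices of a core include two that are close. In a small spot, any two core vertices are close.

For each improper link, designate one of its cells as *far*. If exactly one of its spots is tight, choose the cell in the other spot. For a link inside one cell, designate a far end of each strand arbitrarily. Greedily form *pairs* of unmarked strands from the link that are vertex-disjoint, are extended at the same ends, and have close far ends. At most $200K\gamma d$ unmarked strands of the link remain unpaired. Call all unpaired improper strands *single*. At this point, each spot contains at most $\sqrt\beta d$ ends of single strands.

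Let $w_P$ be the number of single strands with exactly one end in the spot $P$. Cherries and pairs use an even number of edges from each improper link, and $d$ is odd, so $w_P\equiv|P|\pmod2$. Call $P$ *full* if $w_P=|P|$.

While there is a pair between two tight spots, neither of them full, turn it into two single strands. If a link between tight spots still has pairs afterwards, choose its far cell to be a full spot.

The *bundles* are the cherries, stubs, proper strands and pairs. There are at most $\gamma d^2$ of them. The *home* of a pair is the spot containing its near ends, and the home of any other bundle is the spot containing its core vertices. Our choices ensure the following.

- **C1** A tight spot that is not full is the home of every bundle meeting its core.
- **C2** A tight spot that is not isolated has $w_P\ge\beta d$, and each of its exceptional vertices lies on a single strand leaving the spot.

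We call the future paths of the decomposition *routes*. Each single strand gets its own route, which is *crossing* if the strand joins different spots. Give the single strands signs $\pm1$ so that those from each link $L$ sum to $g_L$. This is possible because their number is at least $|g_L|$ and has the parity of $|L|$.

Let $uv$ be the improper edge of a single strand. The end of its route on the side of $u$ will lie in the spot of $u$. If this spot is bipartite, the end will lie in the cell of $u$ when the sign is positive, and in the opposite cell otherwise. The same rule applies to $v$.

For a bipartite spot with cells $A,B$, subtracting the two equations (1) shows that the numbers of ends placed in $A$ and $B$ differ by $|A|-|B|$. We can therefore add *plain* routes, each with both ends in one spot and in opposite cells if it is bipartite, so that every cell $X$ receives exactly $|X|$ ends. In total, $(|P|+w_P)/2$ routes have an end in the spot $P$.

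For each non-isolated spot, *reserve* $\lceil\rho^2d\rceil$ routes with an end in it. Choose crossing routes if the spot is tight, and plain routes otherwise.

### 3.4 Assigning bundles to routes

A *fan* is the set of all cherries with a given centre and home. Let $s=10^5+1$. Randomly partition the vertices into $s$ classes, and randomly split the edges of each $G_i$ between two graphs $G_i'$ and $G_i''$. By Chernoff's bound and **L2**, we may assume the following.

- Any two close vertices have at least $d/K^2$ common $G_i'$-neighbours in each class.
- In a large spot, $G_i''$ is $2\nu$-linked through each class. Each class contains at most a $2/s$ fraction of the core, and each core vertex has $d/s\pm2\gamma d$ neighbours in $G_i$ in each class.
- In each fan, at most $0.51d/s^2$ cherries have their ends in a given ordered pair of classes. Here the ends of each cherry are ordered in advance.

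A *type* is a sequence of four classes. Each large spot has at least $0.53d$ unreserved plain routes, and we distribute these evenly among the types. A bundle has at most four core vertices in its home. It *fits* a type if these vertices, in a fixed order, lie in the classes given by the initial entries of the type.

**Claim 3.3.** *Each bundle can be assigned to an unreserved route with an end in its home so that the following hold.*

- **D1** *Each route receives at most $2\gamma^{2/3}d$ bundles, including at most one stub. These are disjoint from each other and from its single strand, if it has one.*
- **D2** *A bundle with a large home goes to a plain route whose type it fits. A pair with a small home goes to a route with no end in a large spot.*
- **D3** *If a non-isolated tight spot has core $C$ with $|C|=d+1-j$, then each of its plain routes receives at least $j$ vertices outside $C$.*

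*Proof.* Call a fan *heavy* if it has at least $\gamma^{1/3}d$ cherries, and call all bundles outside heavy fans *light*. Each vertex lies in $O(K\gamma^{1/3}d)$ light bundles and on at most $\sqrt\beta d$ single strands. Two bundles *conflict* if they share a vertex or are both stubs.

*Step 1: preparing for* **D3**. Consider a spot $P$ as in **D3** with $j\ge1$ and $T\ge1$ plain routes. Put $N=|C|$ and let $x=|P\setminus C|$, so that $T=(N+x-w_P)/2$. Let $T^*=\max\{T,\lceil N/10\rceil\}$. By **C2**, $T^*\le(1-\beta/3)N/2$.

In this step we consider only bundles with home $P$. Call a fan *ample* if it has at least $T^*+\sqrt\gamma d$ cherries. We *promise* the centre of each ample fan to every plain route of $P$. Let $k$ be $j$ minus the number of ample fans. If $k\le0$, this suffices, so assume $k\ge1$.

Call a bundle *useful* if it contains a vertex outside $C$ that is not the centre of an ample fan. Each vertex of $C$ has at least $j$ neighbours outside $C$. So at least $kN$ edges go from $C$ to outside vertices that are not ample centres.

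By **C1**, each of these edges lies in a single strand or a useful bundle. A single strand or stub contains at most one of them, and any other bundle at most two. Each exceptional vertex of $P$ either has a useful stub or is an ample centre. In the latter case, by **C2**, it lies on a single strand containing none of these edges. The number $U$ of useful bundles therefore satisfies
$$U\ge\frac{kN-w_P+x}{2}=T+\frac{(k-1)N}{2}.\tag{2}$$

If $k=1$, give each plain route one useful bundle, using light bundles first.

If $k\ge2$, then (2) gives $U\ge(1+\beta/6)kT^*$. Temporarily add dummy routes so that there are $T^*$ plain routes. Let $U_1$ be the number of light bundles containing a vertex outside $C$ that is not the centre of a heavy fan. Their conflict graph has maximum degree below $T^*$, so Theorem 2.8 distributes them among the routes as evenly as possible and without conflicts.

Next take each heavy, non-ample fan $\mathcal F$ in turn. Promise its centre to the $|\mathcal F|-\sqrt\gamma d$ routes with the fewest bundles and promises so far. The counts stay within one of each other. The centre of a heavy fan lies in at most $4\gamma d$ light bundles with home $P$, so
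$$U_1+\sum_{\mathcal F}\big(|\mathcal F|-\sqrt\gamma d\big)\ge(1-2\gamma^{1/6})U\ge kT^*.$$
Counting the ample centres, each route now has, or is promised, at least $j$ distinct vertices outside $C$. Discard the dummy routes and unassign their bundles. Each route so far has $O(\gamma d)$ bundles.

*Step 2: the other light bundles.* Assign these greedily. Never use a route that already has $\gamma^{2/3}d$ bundles, which excludes at most $\gamma^{1/3}d$ routes.

If the home is small, at least $d/3$ unreserved routes have an end there and none in a large spot. If it is large, at least $d/(2s^4)$ routes have a fitting type. In both cases only $O(\sqrt\beta d)$ of these routes are blocked by conflicts or by their single strands. To see that Step 1 causes no further problem, note that it assigned cherries from heavy fans only if $k=1$ and all useful light bundles had been used. The remaining light bundles with that home then avoid the centres of those cherries.

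*Step 3: keeping the promises.* If a route does not yet contain a centre promised to it, give it an unused cherry from that fan which is disjoint from it. At least $\sqrt\gamma d$ cherries of the fan are unused, while the route has $O(\gamma^{2/3}d)$ vertices, so this is possible. Each route gains at most $\gamma d$ cherries, and **D3** now holds.

*Step 4: the other cherries.* Assign these greedily, with the same limit on the number of bundles.

A non-isolated small spot has at least $(1+\rho)d/2$ routes with an end in it, by its size or by **C2**. At most $3K\rho^2d$ of these are reserved, and at most $(d+1)/2$ contain the centre of the cherry. In a large spot, at least $0.52d/s^2$ routes have a fitting type, and at most $0.51d/s^2+4\gamma d$ of them contain the centre. In both cases, the two ends of the cherry and the limit exclude only $O(\gamma^{1/3}d)$ further routes. So a choice is always available. ∎

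### 3.5 Joining up the routes

Each exceptional vertex becomes an end of the route containing its stub. In each cell of a non-isolated spot, match the remaining route ends to the core vertices, so that no end is placed on a vertex already in its route. This is possible because each end excludes $O(\gamma^{2/3}d)$ vertices and each vertex is excluded for $O(\gamma d)$ ends. We leave the ends in isolated spots unassigned.

A *join* is a path of length two in some $G_i'$ between close vertices. Make the following joins.

- Join the far ends of every pair, turning it into a path.
- For each route with an end in a non-isolated small spot, start at one such end, or at its stub there if it has one. Join on all of its bundles with that home in turn.
- For each plain route in a large spot, repeatedly join two of the paths formed from its bundles other than the stub, until fewer than $4K$ paths remain.

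There are $O(\gamma d^2)$ joins. We choose their middle vertices greedily, avoiding the route concerned and any vertex already used $\sqrt\gamma d$ times. For a route with a type, we use the first class of the type. At least $d/K^2$ common neighbours are available each time, so this can be done edge-disjointly.

Now consider a large spot. Give each route with a single strand ending there a type, for this spot, containing the classes of its core vertices in the spot. Every route has at most $4K+1$ gaps left to fill in the spot. At each end of a gap that is not an end vertex of the route, extend the route by an unused edge of $G_i'$ to a new vertex in the first class of its type. There are $O(K^2d)$ extensions, so we may use each new vertex at most $K^3$ times.

For each route with more than one gap, choose a fifth class outside its type, using the classes as evenly as possible. By Lemma 2.12 in $G_i''$, fill all but one of its gaps with disjoint paths of length $O(1/\nu)$ through this class, avoiding the end vertices of the route.

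Each route now has exactly one gap in each non-isolated spot containing one of its ends. This gap defines the ends of a task. Its forbidden set consists of the other vertices of the route in that core. Let $H_P$ consist of the unused edges of the graph $G_i$ belonging to $P$. All edges outside these graphs have been used.

Each route has at most $\theta d/2$ vertices so far. In a non-isolated spot, each core vertex lies on at most $\theta d/2$ routes and has lost $O(\sqrt\gamma d)$ edges. It remains to choose the lengths of the tasks.

### 3.6 Choosing lengths

A non-crossing route must have total length $d$. For a crossing route, let $p$ and $p'$ be the lengths on the two sides of the improper edge of its single strand. We require $p+p'=d-1$, with $p,p'$ even for a positive sign and odd for a negative sign.

Consider a bundle that uses edges between two spots. It uses two such edges, and an even number $t\le4$ of edges inside the spot that is not its home, counting the join between its far ends. Call it *domestic* for its home and *foreign* for the other spot.

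The lengths requested in $P$ sum to $e(H_P)$ exactly when
$$d\,\frac{|P|-w_P}{2}+\sum p=e(G[P])+\sum_{\rm domestic}(2+t)-\sum_{\rm foreign}t,\tag{3}$$
where the first sum is over the ends of crossing routes in $P$. Since $G$ is $d$-regular, (3) is equivalent to
$$\sum\Big(p-\frac{d-1}{2}\Big)=\sum_{\rm domestic}(1+t)-\sum_{\rm foreign}(1+t).\tag{4}$$

This is a flow problem whose arcs are the crossing routes. Each link containing one of these bundles has at least $\beta d$ crossing routes. Spreading the amount $1+t$ for each bundle evenly over those routes gives a real solution with $|p-(d-1)/2|\le5\gamma d/\beta$.

Let $w^-$ be the number of negative crossing routes at $P$. Summing (1) over the cells of $P$ gives
$$e(G[P])\equiv\sum_{L\text{ inside }P}g_L=\frac{|P|-w_P}{2}+w^-\pmod2.$$
Thus (3), and hence (4), holds modulo $2$ for any choice with the required parities. Subtract such a choice from the real solution and divide by two. The result is a flow with integer excess at every spot, which can be rounded to an integer flow with the same excesses. This gives an integer solution with the required parities and $p,p'\in[0.49d,0.51d]$.

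The resulting family of tasks in each non-isolated spot is balanced. Its lengths have the right sum by (3). Its degree parities are right because every vertex has odd degree in $G$ and is an end of exactly one route. Finally, in a bipartite spot, each cherry or joined pair is a path of even length with both ends in one cell. So these bundles do not affect admissibility, and our rule for placing the ends makes every length admissible.

If $P$ is isolated, then $H_P=G[P]$, and (3) gives an instance of Lemma 2.6. If $P$ is large, we obtain **B2** with $\sigma=1/20$. Here $J_i$ consists of the type and the fifth class, and $F_i'$ contains at most the two end vertices of the route. Property **A4** holds because the types and fifth classes were distributed evenly and only $O(\sqrt\beta d)$ routes there are not plain. The reserved routes supply the tasks with $F_i=\emptyset$.

For the other small spots we obtain **B3**, with case (b) for tight spots. There the tasks of length at most $0.6d$ come from the crossing routes. The inequality $\ell_i+1+|F_i|\le|V(H_P)|$ for plain routes follows from **D3**.

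Solutions to these problems lie in disjoint cores and avoid the existing vertices of their routes. They therefore complete every route to a path of length $d$, using all remaining edges. This proves Lemma 2.7. ∎

## 4 Decomposing a spot with room to spare

We now prove Lemma 2.4. Choose
$$\gamma\ll1/p\ll1/t\ll\varepsilon\ll\delta\ll\zeta\ll\nu,$$
with $p$ prime and $t$ an integer.

### 4.1 Preparing to split the leftover

By **L2**, there is $Z_0\subseteq Y_0$ with $|Z_0|\le2\zeta N$ through which $H$ is $\zeta^4$-linked. Partition the other vertices into sets $Z_1,\dots,Z_k$, with $k\le2/\zeta$, each of size at most $\zeta N$ and contained in one class. For $1\le j\le j'\le k$, let $X_{jj'}=Z_0\cup Z_j\cup Z_{j'}$.

Using Lemma 2.12 through $Z_0$, find edge-disjoint connected graphs $T_{jj'}$, all of whose edges meet $Z_0$. The vertex set of $T_{jj'}$ is $X_{jj'}$ if $j<j'$, and $Z_0$ if $j=j'$. To construct it, order this set and connect consecutive vertices. The union $T$ of these graphs has maximum degree at most $\delta N$.

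**Claim 4.1.** *Every even graph $L\supseteq T$ on $V(H)$ decomposes into even graphs $L_{jj'}$ with $V(L_{jj'})\subseteq X_{jj'}$.*

*Proof.* For $j<j'$, take the edges of $L$ between $Z_j$ and $Z_{j'}$, and add a subgraph of $T_{jj'}$ to make all degrees even. What remains after doing this for all $j<j'$ is even.

Next, for each $j$, take all remaining edges meeting $Z_j$. Their odd-degree vertices lie in $Z_0$, so adding a subgraph of $T_{jj}$ makes them even. The final remainder is even and lies in $Z_0$, and we add it to $L_{11}$. ∎

### 4.2 Building the absorber

Put $\mu=\lceil4\zeta N\rceil$, $E=\lceil\delta^{3/4}N\rceil$ and $r=\lceil2/\nu\rceil$. For each unordered pair of classes $Y_a,Y_b$, allowing $a=b$, choose a *group* of $\mu$ tasks with $F_i=\emptyset$. By **A2**, the groups can be disjoint. Call these tasks *absorbing*. The *classes of the group* are $Y_a,Y_b,Y_0$ and one further class $Y_c$.

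We build three kinds of structure. All paths in them have lengths between $r$ and $r+3$, and interiors in $Y_0$.

**Spokes.** For the group of $Y_a,Y_b$, list each set $X_{jj'}$ with $Z_j\subseteq Y_a$ and $Z_{j'}\subseteq Y_b$, or vice versa, $\lceil2\delta N\rceil$ times. Pad each to size $\mu$ with vertices of $Y_0$. Call the resulting list $X_1,\dots,X_Q$, so that $Q\le10\delta N/\zeta^2$.

Choose *hubs* $h_0,\dots,h_Q\in Y_c$ that are not ends of tasks in the group, with all hubs of all groups distinct. For each $j\in[Q]$ and $x\in X_j$, join $x$ to both $h_{j-1}$ and $h_j$ by paths called *spokes*. For each fixed $j$, the interiors of these spokes are disjoint and avoid $X_j$.

**Switchers.** Take a $10$-regular graph $\Gamma$ on the absorbing tasks in which every set $S$ of at most half the vertices sends out at least $|S|$ edges. A random regular graph has this property [2]. Let $g=2$ if $H$ is bipartite and $g=1$ otherwise.

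For each edge $ii'$ of $\Gamma$, build $2E$ *switchers*. A switcher consists of two internally disjoint paths with the same ends in $Y_0$ and lengths differing by $g$. Each of $i,i'$ *owns* one path of each switcher, and initially owns the longer one in $E$ of them. (Different gadgets are used to balance path lengths in [12].)

**Frames.** For each absorbing task $i$, choose its own vertex $a_i'\in Y_0$. Connect $a_i$, the switchers of $i$ in sequence, and the hub $h_0$ of its group. Also connect $h_Q$ to $a_i'$. These connections and both paths of each of its switchers form the *frame* of $i$. The paths in a frame meet only as described, and avoid $b_i$.

Choose the ends of the switchers greedily, spreading them over $Y_0$. By **L1** and Lemma 2.12, all these structures can then be built edge-disjointly in $H-T$. Their union has maximum degree at most $3\mu$. Each frame has $O(\delta^{2/3}N)$ vertices, and each vertex other than a hub lies in $O(\delta^{2/3}N)$ frames.

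From the remaining edges, reserve a random subgraph $R$, taking each edge with probability $\delta$. We may assume that $\Delta(R)\le2\delta N$ and that $R$ is $\delta^4$-linked through every class. Let $H'$ be the graph of edges still left.

### 4.3 Solving the tasks with a sparse leftover

Replace each absorbing task by a task from $a_i'$ to $b_i$, with $F_i'=\{a_i\}$ and with $J_i$ the classes of its group. Its new length $\ell_i'$ is $\ell_i$, minus the length of the part of the frame it owns, minus an integer $\lambda_i$.

Choose $\lambda_i$ so that $\ell_i'$ is admissible and $\lambda_i$ is within $2$ of the total number of edges in $T$, $R$ and the spokes divided by the number of absorbing tasks. Then $|\lambda_i|\le E/2$. For all other tasks, put $\ell_i'=\ell_i$. We have $\ell_i'\ge\nu N/2$ and $\sum_i\ell_i'=e(H')\pm O(N)$.

**Claim 4.2.** *There are edge-disjoint paths in $H'\cup R$ solving these tasks, with interiors avoiding $F_i'$ and the classes in $J_i$. They cover all of $H'$ except a subgraph of maximum degree $O(\varepsilon N)$.*

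*Proof.* Give each task a *connecting class* outside $J_i$, greedily choosing the one with least total length so far. Say that the task *excludes* this class and those in $J_i$. By **A4**, each class is excluded by tasks of total length at most $\sigma e(H')/15$.

*Tiles.* We use cyclic labels as in Alon's work on linear arboricity [1]. Orient the edges between each pair of classes, and inside each class, so that in- and out-degrees in each of these graphs differ by at most one. Give each vertex a random label in $\mathbb Z_p$.

Partition $\mathbb Z_p$ into $t$ almost equal cyclic intervals, with $0$ not at the end of an interval. A *round* is a pair $(c,z)\in\mathbb Z_s\times(\mathbb Z_p\setminus\{0\})$. It has one *block* for each interval $I$ and each unordered pair $\{a,b\}$ with $a+b=c$. The vertices of this block are those of $Y_a\cup Y_b$ with labels in $zI$. Its arcs are those between $Y_a$ and $Y_b$ that increase the label by $z$ and stay in $zI$.

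The blocks of a round partition the vertices. Each block is acyclic, and different blocks have no common arcs. Call a vertex *extreme* in a round if its label corresponds to the end of an interval. Each vertex is extreme in at most $2st$ rounds. By Chernoff's bound, we may assume the following, where $\Delta=\lceil(1+\sigma/40)D/(2sp)\rceil$.

- Each block has at most $N/t$ vertices, and each round has at most $3tN/p$ extreme vertices.
- All in- and out-degrees in a block are at most $\Delta$. For a non-extreme vertex, they are at least $(1-\sigma/15)\Delta$ and differ by at most $N^{2/3}$.
- The edges of $H'$ in no block form a graph of maximum degree at most $\varepsilon^3N$.

In each block, add $\Delta-\max\{d^+(v),d^-(v)\}$ loops at each vertex $v$. Apply König's theorem to the bipartite graph of out-copies and in-copies, using $\Delta$ colours, and delete the loops. This decomposes the block into $\Delta$ linear forests, which we call *tiles*. The vertex $v$ is an end of a non-trivial path in exactly $|d^+(v)-d^-(v)|$ of these tiles. Over all blocks, each vertex is such an end at most $spN^{2/3}+2st\Delta\le\varepsilon^3N$ times.

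*Allocating tiles.* Assign each task independently to a round, with probability proportional to the number of arcs in the round. By Hoeffding's inequality, we may assume that in each round the following holds. There is $\kappa=1\pm\varepsilon$ such that the *demands* $\kappa\ell_i'$ of its tasks sum to its number of arcs, and each class is excluded by at most a $\sigma/8$ fraction of this demand.

Fix a round. For each block $B$, let $w_B=e(B)/\Delta$, and put $W=\sum_Bw_B\ge(1-\sigma/10)N$. The demands sum to $\Delta W$, and each is at most $(1-\sigma/2)W$. Call $B$ *allowed* for $i$ if $i$ excludes neither of its classes. We claim that there are $x_{iB}\in[0,1]$, zero unless $B$ is allowed for $i$, such that
$$\sum_ix_{iB}=\Delta\qquad\text{and}\qquad\sum_Bx_{iB}w_B=\kappa\ell_i'.$$

For a set $S$ of blocks, let $w(S)$ be its total weight, and let $w_i(S)$ be the weight of its members allowed for $i$. By max-flow min-cut, it suffices to show that
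$$\sum_i\min\{\kappa\ell_i',w_i(S)\}\ge\Delta w(S).$$
If $w(S)\ge(1-\sigma/4)W$, then $w_i(S)\ge w(S)-24N/s\ge\kappa\ell_i'$ for all $i$, and the inequality holds. Otherwise, the $i$th term is at least $\kappa\ell_i'w_i(S)/((1-\sigma/4)W)$. Each block is allowed for at least a $1-\sigma/4$ fraction of the demand, so summing proves the inequality again.

Independently for each block $B$ of each round, choose a random set of tasks that contains $i$ with probability $(1-3\varepsilon)x_{iB}$ and has size within one of $(1-3\varepsilon)\Delta$. Give these tasks distinct tiles of $B$ uniformly at random. From each tile given to task $i$, delete $F_i'$ and the two ends of the task.

The tiles of one task are vertex-disjoint. Their edge counts and path counts are sums of at most $st$ independent variables, each at most $N/t$. By Hoeffding's inequality, with high probability each task gets a linear forest with between $(1-5\varepsilon)\ell_i'$ and $(1-\varepsilon)\ell_i'$ edges and $O(\varepsilon^3N)$ non-trivial paths.

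By **A3**, any given edge is lost in a deletion with probability $O(\gamma N/\Delta)$. The number lost at a vertex is a sum of at most $sp$ independent variables, each at most $2\Delta$. So we may also assume that every vertex loses at most $\varepsilon^3N$ edges in this way. The unallocated tiles have maximum degree $O(\varepsilon N)$.

*Connecting.* For each task, connect its first end, the non-trivial paths of its forest, and its last end, in order. Use Lemma 2.12 in $R$ through its connecting class, avoiding $F_i'$, its ends and its earlier connections.

Give every connection but the last length at most $\delta^{-4}+2$. Choose the last length so that the total is exactly $\ell_i'$. This length is admissible, since $\ell_i'$ is, and it lies between $\varepsilon\ell_i'/2$ and $5\varepsilon N$. Each vertex is an end of $O(\varepsilon^3N)$ requests and the total length is $O(\varepsilon N^2)$, so the lemma applies. ∎

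### 4.4 Absorbing and correcting the lengths

Let $L$ consist of the edges of $H$ outside the spokes, the frames and the paths from Claim 4.2. Then $T\subseteq L$ and $\Delta(L)\le4\delta N$.

Moreover, $L$ is even. Indeed, within each group, the spokes form $\mu$ trails from $h_0$ to $h_Q$. Together with the frames and the new paths, they give one trail between the original ends of every task. The original family is balanced, so the remaining degrees are even.

Split $L$ using Claim 4.1. Decompose each $L_{jj'}$ into $\lceil2\delta N\rceil$ vertex-disjoint unions of cycles, possibly empty, one for each occurrence of $X_{jj'}$ in our lists.

Fix a group and $j\in[Q]$. Orient the cycles allocated to $X_j$. They define a permutation $\pi$ of $X_j$ that fixes the vertices on no cycle. For $x\in X_j$, form a *segment* from the spoke joining $h_{j-1}$ to $x$, the edge $x\pi(x)$ if $\pi(x)\ne x$, and the spoke joining $\pi(x)$ to $h_j$. These $\mu$ segments are paths. They decompose the cycles and spokes belonging to $X_j$, and each vertex is interior to at most two of them.

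For $j=1,\dots,Q$ in turn, we match these segments to the tasks of the group. A task *occupies* its frame, the vertex $b_i$, and the segments it has already received. At every stage, each task occupies at most $\sqrt\delta N$ vertices, and each vertex other than a hub is occupied by at most $\sqrt\delta N$ tasks of the group.

A task thus occupies an interior vertex of at most $2\sqrt\delta N$ segments. The interior of a segment meets the occupied sets of at most $(2r+10)\sqrt\delta N$ tasks. Both numbers are below $\mu/2$. Hence there is a perfect matching giving each task a segment whose interior it does not occupy.

Each absorbing task now has an $a_i,b_i$-path, consisting of its owned part of the frame, its segments, and its path from Claim 4.2. The last of these has interior disjoint from the others, since it avoids $a_i$ and the classes of the group. Together with the paths of the other tasks, these paths decompose $H$.

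Write the length for an absorbing task as $\ell_i+ge_i$. Each $e_i$ is an integer, by admissibility, and $|e_i|\le E$. Also $\sum_ie_i=0$, since the lengths sum to $e(H)$ and all other tasks are solved exactly.

For each set $S$ of absorbing tasks, $|\sum_{i\in S}e_i|$ is at most $E$ times the number of edges of $\Gamma$ leaving $S$. So $\Gamma$ has an integer flow of at most $E$ on each edge with net outflow $e_i$ at $i$. For every unit sent from $i$ to $i'$, exchange the paths in one of their switchers whose longer path is owned by $i$. Both paths of a switcher lie in both frames, so this creates no repeated vertex. Every task now has its prescribed length, which proves Lemma 2.4. ∎

## 5 Decomposing the near-cliques

### 5.1 Proof of Lemma 2.5

By Theorem 2.10, $H$ decomposes into at most $(D+2\varepsilon N)/2$ linear forests. There are at least $m$ of them, and the $m$ largest have at least $(1-6\varepsilon)N$ edges on average. Restrict the $i$th of these to $S_i$, and delete its edges at $a_i$ and $b_i$. Counting isolated vertices, the resulting forests have at most $4\varepsilon N^2$ components in total.

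Complete each forest to a cycle on $S_i$ by adding *fake* edges, one of which is $a_ib_i$. We eliminate the other fake edges one at a time by rotations. Call an edge of $H\cup R$ *free* if it is not currently a real edge of any cycle. Every vertex has at least $\eta N$ free edges, since $\delta(H\cup R)\ge2m+\eta N$.

Deleting a fake edge other than $a_ib_i$ from the $i$th cycle leaves a path $v_1\dots v_k$. Consider the indices $x$ for which $v_1v_x$ is free and the indices $y$ for which $v_kv_y$ is free. Ignore $1,2,k-1,k$ and the positions of $a_i,b_i$. By splitting at a median, we find $\eta N/5$ indices of each kind such that either always $x<y$ or always $y<x$.

In the first case, take a free edge of $R$ of the form $v_{x-1}v_{y+1}$. Use it, $v_1v_x$ and $v_kv_y$ in place of $v_{x-1}v_x$ and $v_yv_{y+1}$. In the second case, take a free edge $v_{x+1}v_{y-1}$ of $R$. Use it, $v_1v_x$ and $v_kv_y$ in place of $v_xv_{x+1}$ and $v_{y-1}v_y$.

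In either case we obtain a cycle on $S_i$ that contains the fake edge $a_ib_i$ and has fewer fake edges. At most $12\varepsilon N^2<\eta^4N^2$ edges of $R$ are ever used, so the required free edge always exists. Finally, delete the fake edges $a_ib_i$. ∎

### 5.2 Proof of Lemma 2.6

Choose absolute constants $\eta,\tau,\xi,\varepsilon_0$ in this order, each sufficiently small in terms of the previous ones. Some vertex has degree $d$, so $k=N-d-1$ is non-negative. Put
$$T=(N-b)/2,\qquad\kappa=(k+b)/2,\qquad m=\lfloor\eta N\rfloor.$$
These are integers, since $dN-b=2e(H)$ and $d$ is odd. Call the $b$ paths with prescribed starts *short* and the other $T$ paths *long*.

*Vertex sets.* We first choose the vertices omitted by each path, so that every vertex is omitted $\kappa$ times and hence lies on $(d+1)/2$ paths. A long path must omit $k$ vertices. The $j$th short path must omit $o_j=N-p_j-1$ vertices, none equal to $u_j$. Our hypothesis gives
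$$\sum_jo_j+kT=N\kappa.\tag{5}$$

By max-flow min-cut, the short paths can make their choices with no vertex omitted more than $\kappa$ times provided that, for each $I\subseteq[b]$,
$$\sum_{j\in I}o_j\le\sum_v\min\big\{\kappa,\ |\{j\in I:u_j\ne v\}|\big\}.$$
If $|I|\le\kappa$, the right side is $(N-1)|I|$, which suffices. Otherwise it is at least $N\kappa-b$, which suffices by (5) unless $k=0$ and $I=[b]$. In that case $N=d+1$, and every non-neighbour of a vertex occurs in the list $u_1,\dots,u_b$. So no vertex occurs more than $b/2=\kappa$ times, and the right side equals $N\kappa$.

Each vertex still has to be omitted at most $\kappa$ more times, and these numbers sum to $kT$. Sort the vertices by these numbers and deal them cyclically into sets $Z_x$, $x\in\mathbb Z_3$. Each $Z_x$ then accounts for at least $km$ of the remaining omissions.

List $km$ omissions from $Z_x$, with equal vertices consecutive, and deal them cyclically to $m$ long paths. Call these paths *special of type $x$*. Deal the remaining omissions in the same way to the other $T-3m$ long paths, which we call *ordinary*. As $\kappa\le m\le T-3m$, no path receives the same vertex twice.

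*Ends.* Choose disjoint $m$-sets $A_x,U_x\subseteq Z_{x+1}$ for each $x$, and write $A$ and $U$ for their unions. We make each vertex outside $U$ an end of one path containing it. First greedily give each short path an end other than its start, and each special path of type $x$ an end in $Z_x$. Then give two ends to each ordinary path by a perfect matching. This exists because each such path omits only $k$ vertices and each vertex is omitted only $\kappa$ times.

*Most of the paths.* Reserve edge-disjoint random subgraphs $R$ and $R_0$ of $H$, taking each edge with probability $\xi$ and $p=4\eta-2\xi$, respectively. Assign each edge of $R_0$ to a uniformly random $x$ for which it avoids $Z_x$, giving graphs $Q_x$ on $V(H)\setminus Z_x$. These have degrees $2m\pm2\xi N$. We fix an outcome in which their degrees and codegrees in each $Z_y$, and the edge counts of all reserved graphs between sets of linear size, are within $o(N)$ and $o(N^2)$ of their expectations.

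Avoiding $R\cup R_0$, greedily construct the short paths on their prescribed vertex sets. For each special path of type $x$, also construct an initial part. This starts at its assigned end, covers all its vertices in $Z_x$, and finishes at its own vertex of $A_x$. Each vertex has only $O(\eta N)$ non-neighbours or unavailable edges throughout, so the minimum degree condition for Hamilton paths applies every time.

The unused edges outside $R\cup R_0$ now have degrees
$$N-6m+\xi N\pm O(\varepsilon_0N)\ge2(T-3m).$$
Lemma 2.5, using $R$, therefore supplies all the ordinary paths. The edges outside $R_0$ that remain unused form a graph of maximum degree at most $3\xi N$.

Let $J$ be the graph of all unused edges. Each vertex belongs to the chosen vertex sets of $(d+1)/2$ paths, and $2m$ of these are special paths that have yet to pass through it. Hence
$$d_J(v)=4m-\mathbf 1_{v\in A}-\mathbf 1_{v\in U}.\tag{6}$$

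*Splitting the remainder.* We partition $J$ into graphs $J_x$ on $V(H)\setminus Z_x$ with degrees
$$f_x(v)=2m-\mathbf 1_{v\in A_x}-\mathbf 1_{v\in U_x}.$$
Start with $J_x=Q_x$, and add each other edge of $J$ to any graph in which it is allowed. The errors $d_{J_x}(v)-f_x(v)$ are $O(\xi N)$. By (6), the two errors at each vertex sum to zero.

For $x\ne y$, let $\pi(x,y)$ be the parity of the sum of the errors of $J_x$ over $Z_y$. The two values with a given $y$ agree, by the last observation. The two with a given $x$ agree, since $\sum_vf_x(v)$ is even. So all six are equal. If they are odd, move one vertex from $U_x$ to $U_{x+2}$ for each $x$. This preserves $U$ and each $|U_x|$, and makes all six even.

Now fix $y$, and let $x,x'$ be the other two indices. Pair up the unit errors of $J_x$ in $Z_y$. Each pair can be corrected by exchanging edges between $J_x$ and $J_{x'}$ along a trail in $Z_y$ that alternates between $Q_x$ and $Q_{x'}$. Use a trail of length two for errors of opposite signs, and of length three for errors of the same sign.

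Any two vertices of $Z_y$ have at least $p^2N/20$ alternating paths of length two between them, in either order. There are $O(\xi N^2)$ corrections. We can thus make them greedily and edge-disjointly, using each vertex $O(\sqrt\xi N)$ times.

*The special paths.* Add to $J_x$ a vertex $\infty$ with arcs to $A_x$ and from $U_x$, and orient the edges of $J_x$ at random. Recall that $J_x$ contains all but $O(\xi N^2)$ edges of $Q_x$, and all but $O(\sqrt\xi N)$ at each vertex. So, with high probability, the following hold in $J_x$.

- In- and out-degrees differ by at most $N^{2/3}$.
- Any ordered pair of vertices is joined by $\Omega(p^2N)$ directed paths of length two.
- Any two disjoint sets of size $\tau N/10$ have $\Omega(p\tau^2N^2)$ arcs between them in each direction.

Greedily reverse $O(N^{5/3})$ edge-disjoint directed paths of length two to make the digraph $m$-regular. The third property survives. It implies that, for any set $S$ containing at least a $\tau$ fraction of the vertices, all but at most a $\tau/2$ fraction of the vertices have $\Omega(p\tau^2N)$ in-neighbours in $S$. The digraph is therefore a robust $(\nu',\tau)$-outexpander for some constant $\nu'>0$.

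By Theorem 2.11, it decomposes into $m$ Hamilton cycles. Deleting $\infty$ decomposes $J_x$ into Hamilton paths of $V(H)\setminus Z_x$, one starting at each vertex of $A_x$. Appending these to the initial parts completes the special paths, and uses every remaining edge. ∎

## 6 Concluding remarks

The exponent $1+c$ in Theorem 1.3 cannot exceed $2$. For odd $d\ge3$, take $d$ copies of a graph on $d+2$ vertices in which one vertex has degree $d-1$ and all others have degree $d$. Join a new vertex to the vertex of degree $d-1$ in each copy. This gives a $d$-regular graph with $(d+1)^2$ vertices.

The number of edges in each copy is congruent to $(d-1)/2$ modulo $d$. In a decomposition into paths of length $d$, each of the $d$ new edges would therefore be the middle edge of its path. That path would continue along another new edge, a contradiction. It would be interesting to decide whether every $d$-regular graph of odd degree with $o(d^2)$ vertices has the decomposition.

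Conjecture 1.2 remains open in general. We use the bound on the number of vertices both to obtain short connections inside the spots and to ensure that the exceptional edges are few compared with $d^2$. In much sparser graphs, a region with about $d$ vertices may consist entirely of exceptional vertices, and a different way to route the paths would be needed.

Finally, Bondy [3] conjectured that every $d$-regular graph has a collection of paths of length $d$ covering every edge twice, with every vertex an end of exactly two of the paths. Taking each path twice in Theorem 1.3 confirms this for large odd $d$ and at most $d^{1+c}$ vertices.
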